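\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\PP}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\textsf{Step #1.}}

\begin{document}
\title{Rank rigidity of singular Riemannian foliations on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be an irreducible singular Riemannian foliation with closed leaves on a round sphere. We prove that if every horizontal great circle lies in a horizontal great $2$-sphere, then the leaves of $\F$ are the orbits of an isometric action. This extends Thorbergsson's homogeneity theorem from polar foliations to arbitrary ones. In particular, $\F$ is homogeneous whenever its codimension exceeds its dimension by at least two. The octonionic Hopf fibration shows that two cannot be replaced by one.
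\end{abstract}
\maketitle

\section{Introduction}

We first give the definitions needed for our main result, Theorem \ref{main}, and for its two corollaries.

\begin{dfn}
A \emph{singular Riemannian foliation} (s.r.f.) of a complete Riemannian manifold is a partition into connected immersed submanifolds, the \emph{leaves}, with two properties:
\begin{enumerate}
\item the smooth vector fields tangent to all leaves span the tangent spaces of the leaves;
\item a geodesic normal to one leaf is \emph{horizontal}, that is, normal to each leaf on its way.
\end{enumerate}
\end{dfn}

Near any point, an s.r.f.\ is diffeomorphic to the product of a Euclidean space with the cone over an s.r.f.\ of a round sphere \cite{Mo}. These foliations of spheres describe the fibers of the exceptional divisors in Alexandrino's desingularization \cite{Al}. For leaf closures of regular foliations, the case desingularized earlier by Molino, they are \emph{homogeneous}: their leaves are the orbits of a connected group of isometries. In general they are not. Inhomogeneous examples include most isoparametric foliations of Ferus, Karcher and M\"unzner \cite{FKM}, the Hopf fibration $S^{15}\to S^8$, and most of Radeschi's Clifford and composed foliations \cite{Ra2}. Deciding which local models come from groups is a basic problem of the theory.

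\begin{dfn}
An s.r.f.\ of a round sphere is \emph{irreducible} if no proper great subsphere is a union of leaves. It has \emph{higher rank} if every horizontal great circle is contained in a great $2$-sphere that meets all leaves orthogonally.
\end{dfn}

\begin{thm}\label{main}
An irreducible s.r.f.\ of higher rank with closed leaves on a round sphere is homogeneous.
\end{thm}

For polar foliations of codimension at least two this is the theorem of Thorbergsson \cite{Th}, reproved by Olmos \cite{Ol} and by Heintze and Liu \cite{HL}. Polarity means that the O'Neill tensor $A$ vanishes. Higher rank only asks that each horizontal $x$ has an independent horizontal $y$ with $A_xy=0$. O'Neill's formula therefore gives the following.

\begin{cor}\label{curv}
Let $\F$ be an irreducible inhomogeneous s.r.f.\ of $S^n$ with closed leaves. For almost every tangent vector $v$ to the principal part of $S^n/\F$, all tangent planes containing $v$ have curvature strictly greater than $1$.
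\end{cor}

Higher rank is automatic when the leaves are small.

\begin{cor}\label{dim}
An irreducible s.r.f.\ of $S^n$ with closed leaves of dimension at most $k$ is homogeneous if $n\ge 2k+2$.
\end{cor}

The octonionic Hopf fibration has $n=2k+1$. Homogeneity was known for regular foliations other than this one, by Gromoll and Grove \cite{GG}, Wilking \cite{Wi}, and Lytchak and Wilking \cite{LW}. For singular foliations it was known when $k\le3$, by Radeschi \cite{Ra1}.

\begin{rem}
Neither irreducibility nor higher rank can be dropped from Theorem \ref{main}. The suspension of an inhomogeneous foliation has higher rank but is reducible. The octonionic Hopf fibration is irreducible but does not have higher rank. We do not treat non-closed leaves.
\end{rem}

\begin{rem}
Our proof uses Thorbergsson's theorem and does not reprove it. The idea of building Killing fields from data that are constant along a leaf goes back to \cite{GG,Ol,HL}. The connection in Section \ref{nowalls} is modeled on Ward's construction for bundles that are trivial on lines \cite{Wa}. For group actions, planes of curvature $1$ in the orbit space were studied by Gorodski and Lytchak \cite{GL}.
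\end{rem}

Section \ref{prop} collects properties of horizontal subspaces. Section \ref{nowalls} proves Theorem \ref{main} when the leaf space has no boundary. Section \ref{walls} studies the boundary, and Section \ref{end} completes the proofs.

\section{Properties of horizontal subspaces}\label{prop}

We extend $\F$ by homotheties to $V=\R^{n+1}$. Let $k$ be the dimension of the regular leaves and $c=\dim V-k$; we may assume $c\ge2$. The leaf through $x$ is $L_x$, with tangent space $T_x$ and normal space $\nu_x$. We use four known facts.

\begin{enumerate}
\item[(F1)] Near $z$, the leaves cut the slice $z+\nu_z$ along an s.r.f.\ $\F_z$ of $\nu_z$ that is invariant under homotheties. A local diffeomorphism that is the identity on the slice carries $\F$ to $T_z\times\F_z$ \cite{Mo,LT}.
\item[(F2)] A horizontal geodesic tangent to a stratum lies in that stratum, apart from isolated points \cite{Mo,AT,LT}.
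\item[(F3)] The endpoint map of a foliated normal field along a regular leaf is a submersion into a leaf \cite{AT}.
\item[(F4)] The algebra $\A$ of basic polynomials (those constant on leaves) is graded, finitely generated and separates the leaves. Averaging over the leaves takes homogeneous polynomials to polynomials \cite{LR}.
\end{enumerate}

A subspace $\Pi\subset V$ is \emph{horizontal} if $\Pi\subset\nu_x$ for all $x\in\Pi$. We use projective language: \emph{lines} and \emph{planes} are horizontal subspaces of dimension $2$ and $3$. For a line $\ell$ put $\nu(\ell)=\bigcap_{x\in\ell}\nu_x$. If $u\in\nu(\ell)$, then $\ell+\R u$ is horizontal. So higher rank means that $\dim\nu(\ell)\ge3$ for all $\ell$.

The algebra $\A$ is closed under $\ip{\grad f,\grad h}$. Let $V^\circ$ be the saturated Zariski open set of regular points at which gradients of basic polynomials span $\nu_x$. The pairs $(p,q)$ with $p\in V^\circ$ and $q\in\nu_p$ form an irreducible smooth variety $\mathcal N$, and \emph{generic} lines are understood in this sense. Every line is a limit of generic ones.

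All our constructions are semialgebraic. Hence leaves and strata are analytic, and after shrinking an open set of parameters we may assume smooth dependence and constant dimensions. We do so without comment.

\begin{lemma}\label{span}
If a nonempty open subset of a leaf $L\neq\{0\}$ lies in a proper subspace, then $\F$ is reducible.
\end{lemma}
\begin{proof}
By analyticity $L^\perp\ne0$. The distances to the leaves $\pm L$ are basic, so the functions $x\mapsto\max_{y\in L}\ip{\pm x,y}$ are basic. Their common zero set is $L^\perp$.
\end{proof}

A \emph{lift} of a horizontal subspace $\Pi$ is a linear map $\iota:\Pi\to V$ with $\iota x\in L_x$ for all $x$.

\begin{lemma}\label{lifts}
Suppose $\Pi$ meets $V^\circ$. The lifts form a $k$-manifold. Let $W\subset\Hom(\Pi,V)$ be its tangent space at the inclusion. Then:
\begin{enumerate}
\item[(a)] $Wx=T_x$ for all $x\in\Pi$;
\item[(b)] $\ip{wx,w'x'}=\ip{wx',w'x}$ for $w,w'\in W$;
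\item[(c)] for $f,h\in\A$, the number $\ip{\grad f(\iota x),\grad h(\iota x')}$ does not depend on $\iota$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $p\in\Pi\cap V^\circ$ and choose $h_x\in\A$, linear in $x\in\Pi$, with $\grad h_x(p)=x$. For $p'\in L_p$ the map $x\mapsto\grad h_x(p')$ is a lift, by (F3). Any lift is isometric, and it has horizontal image because its short segments realize distances between leaves. So it is determined by $p'=\iota p$.

Now (a) follows from (F3), and $wx=\Hess h_x(wp)$ gives (b) for $x'=p$. The number $f(\grad(h_x+th)(p'))$ does not depend on $p'$. Its derivative at $t=0$ gives (c) for $x'=p$. Finally, such points $p$ are dense in $\Pi$.
\end{proof}

A subspace $W\subset\Hom(\Pi,V)$ satisfying (b) is called \emph{symmetric}. We extend everything complex linearly. Symmetry has two consequences:
\begin{equation}\label{real}
wz=0\ \Rightarrow\ w\Pi\perp Wz,\qquad\quad w(x+ix')=0\ \Rightarrow\ wx=wx'=0 .
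\end{equation}
In the second, $x,x'$ are real and $w$ may be complex; it holds because $|w(x+ix')|^2=|wx|^2+|wx'|^2$ in the Hermitian norm. If $\dim\Pi=2$, we call $W$ \emph{clean} when $w\mapsto wx$ is injective for all complex $x\neq0$. For symmetric $W$ it suffices to check real $x$.

\begin{lemma}\label{clean}
Let $W$ be clean.
\begin{enumerate}
\item[(a)] The spaces $Wx$, for infinitely many non-proportional $x$, have zero intersection.
\item[(b)] A holomorphic section of $x\mapsto V_\C/Wx$ of degree $-1$ has the form $wx'/(x\wedge x')$ for a unique $w\in W_\C$.
\end{enumerate}
\end{lemma}
\begin{proof}
A vector in the intersection lies in every $Wx$. So it equals $w(x)x$ with $w(x)$ holomorphic of degree $-1$, and it vanishes. In (b), the space of sections is $H^1(\mathbb P^1,\mathcal O(-2))\otimes W$, and the given map from $W_\C$ to this space is injective by (a).
\end{proof}

For symmetric $W$ define
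\[\T(W)=\{\delta\in\Hom(\Pi,V):\ \ip{wx,\delta x'}=\ip{wx',\delta x}\text{ for all }w,x,x'\}.\]
If $\dim\Pi=2$ and $W$ is injective at a complex point $x$, then $\delta\mapsto\delta x$ is onto. For a line $\ell$ with basis $(p,q)\in\mathcal N$, differentiating the condition $q\perp T_p$ shows that $\T(W)$ is the tangent space of $\mathcal N$.

\emph{From now on $\F$ is irreducible and of higher rank.} Let $\PP$ be a small open set of bases $(p,q,u)$ of planes $\Pi$, where $\ell=\operatorname{span}(p,q)$ is generic. It is open in a bundle over $\mathcal N$ with fiber $\nu(\ell)=(W\ell)^\perp$. Its tangent space is $\T=\T(W)$: it is contained in $\T$, it maps onto $\T(W|_\ell)$, and both spaces have kernel $\nu(\ell)$ under this map. In particular,
\begin{equation}\label{onto}
\T(W)\to\T(W|_\ell)\quad\text{is onto for generic }\ell\subset\Pi .
\end{equation}

\begin{lemma}\label{res}
Let $\dim\Pi=3$. Let $W$ be symmetric, satisfy \eqref{onto}, and contain no nonzero map that vanishes on a line. For finitely many distinct points $z_i$ of $\Pi$ put
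\[K_i=\{w:wz_i=0\},\qquad N_i=\{\delta z_i:\delta\in\T(W)\}^\perp,\]
and let $P_i$ be the orthogonal projection onto $N_i$. Then $K_i\Pi\subset N_i$, $N_i\perp Wz_i$, and the $N_i$ are linearly independent. Moreover, $\delta\mapsto(P_i\delta)_i$ maps $\T(W)$ onto $\bigoplus\T(K_i)$, where $K_i$ is viewed as a clean subspace of $\Hom(\Pi/z_i,N_i)$.
\end{lemma}
\begin{proof}
The first two assertions are immediate. The annihilator $\T^\perp\subset V\otimes\Pi$ is spanned by the tensors $j(w,x\wedge x')=wx\otimes x'-wx'\otimes x$. Identify $\Lambda^2\Pi$ with $\Pi^*$. By \eqref{real}, $j(\cdot,\lambda)$ is injective for every complex $\lambda\ne0$.

Suppose $\sum t_i\in\T^\perp$ with $t_i\in N_i\otimes\Pi$, and write $t_i(\lambda)\in N_i$ for the contraction. Since $N_i\otimes z_i\subset\T^\perp$, the tensor
\[\sum_i\bigl(t_i-t_i(\lambda)\otimes z_i/\lambda(z_i)\bigr)\]
lies in $\T^\perp\cap(V\otimes\ker\lambda)$. By \eqref{onto} it equals $j(w(\lambda),\lambda)$, where $w(\lambda)$ is rational with at most simple poles along the sets $\lambda(z_i)=0$.

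The residue $w_i(\lambda)$ satisfies $j(w_i(\lambda),\lambda)=-t_i(\lambda)\otimes z_i$. So it is regular of degree $0$ on the pencil $\lambda(z_i)=0$, hence constant. Taking $\lambda=z_i\wedge x$ gives $w_i\in K_i$ and $t_i(z_i\wedge x)=w_ix$. Thus each $t_i$ annihilates $\T(K_i)$. This proves surjectivity. Evaluating at a generic $x$ shows that $(P_i):V\to\bigoplus N_i$ is onto, which is the independence.
\end{proof}

If $z$ is a unit vector of $\Pi$ that depends smoothly on the point of $\PP$, we write $\dot z$ for its derivative along $\delta\in\T$, and $Z_z$ for the space of all $\dot z$. Then $\dot z\equiv\delta z$ modulo $\Pi$, so $N_z=(Z_z+\Pi)^\perp$. The points we use are carried along by the lifts, so $T_z\subset Z_z$.

\section{Proof of Theorem \ref{main} without boundary}\label{nowalls}

In this section we assume that a generic line has no singular point. The complex points of $\Pi$ at which $W$ is not injective form an algebraic set that misses a line, hence a finite set. By \eqref{real} they are real. They are the singular points $z_i$ of $\Pi$, and we apply Lemma \ref{res} to them. We write $Z_i=Z_{z_i}$ and
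\[D_i=\{\delta\in\T:P_j\delta=0\text{ for all }j\ne i\}.\]
If there is at least one singular point, then $\T=\sum D_i$.

\subsection{Osculating Killing fields}
By Lemma \ref{clean}(a), the vectors $\grad f(x)$ with $f\in\A$ and $x\in\Pi$ span $V$. By Lemma \ref{lifts}(c), each lift extends to a unique isometry that sends $\grad f(x)$ to $\grad f(\iota x)$. Differentiating, each $w\in W$ extends to a skew endomorphism of $V$, again called $w$. With $(wf)(y)=\ip{wy,\grad f(y)}$, it satisfies
\begin{equation}\label{osc}
wf=0\quad\text{and}\quad\grad(wf)=0\quad\text{on }\Pi,\qquad f\in\A .
\end{equation}
So $W$ is a subbundle of $\PP\times\mathfrak{so}(V)$.

A linear map on $\Pi$ whose value at a generic $x$ lies in $Wx$ belongs to $W$, because a holomorphic function of degree $0$ off a finite set is constant. Hence \eqref{osc} shows that the derivative of a section $w$ has the form
\[\delta w=\nabla_\delta w+\Phi^w(\delta),\qquad \nabla_\delta w\in W,\quad \Phi^w(\delta)\Pi=0 .\]
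Here $\nabla$ is a connection and $\Phi$ is a tensor. Let $R$ be the curvature of $\nabla$. For a section $w$ of $K_i$, differentiating $wz_i=0$ gives
\begin{equation}\label{zdot}
w\dot z_i=-(\nabla_\delta w)z_i .
\end{equation}

If $\Phi=0$, then $W\subset\mathfrak{so}(V)$ is constant, and $wf$ vanishes on an open set. The connected group of isometries fixing $\A$ then has $k$-dimensional orbits. These are open and closed in the generic leaves, so $\F$ is homogeneous. We assume $\Phi\neq0$ and derive a contradiction.

\begin{prop}\label{loc}
There are tensors $\Theta_i\in S^2N_i\otimes K_i$, linear in $w$, such that $\Phi=\sum\Phi_i$ and $R=\sum R_i$, where for $\det(x,x',z_i)=1$
\begin{align*}
\Phi_i^w(\delta)v&=\Theta_i(\delta x,v)x'-\Theta_i(\delta x',v)x,\\
R_i(\delta,\delta')w&=\Theta_i(\delta x',\delta'x)-\Theta_i(\delta x,\delta'x').
\end{align*}
Each $\Phi^w_i(\delta)$ lies in $\Lambda^2N_i$.
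\end{prop}
\begin{proof}
By \eqref{osc}, the section $y\mapsto wy \bmod T_y$ vanishes to second order at the regular points $x\in\Pi$. Let $-\theta_x\in S^2V^*\otimes V/T_x$ be its second derivative. Differentiating the second equation in \eqref{osc} gives
\[\theta_x(\delta x,v)\equiv\Phi^w(\delta)v\pmod{Wx}.\]
By \eqref{onto}, $\delta\mapsto\delta x$ is onto at all complex points of a generic real line, hence off a finite set. By Hartogs' theorem, $\theta$ is a regular section of degree $-1$ away from the $z_i$.

For $\lambda=x\wedge x'$ with all $\lambda(z_i)\ne0$, Lemma \ref{clean}(b) gives $\Theta(\lambda)\in S^2V^*\otimes W$ with $\theta_x\equiv\Theta(\lambda)x'$. It is regular of degree $-1$ in $\lambda$. Lemma \ref{clean}(a) gives
\begin{equation}\label{Phi}
\Phi^w(\delta)v=\Theta(\lambda)(\delta x,v)x'-\Theta(\lambda)(\delta x',v)x .
\end{equation}

We find the pole of $\Theta$ at $z=z_i$. First, $\theta_{z+ty}=O(1/t)$. Indeed, in the chart of (F1) subtract from $w$ a constant field tangent to the leaves, so that the difference vanishes at $z$. The projection onto the normal spaces is homogeneous of degree $0$ in this chart, and the estimate follows from the product rule.

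Take generic real $x,y$ and $\lambda_t=(z+ty)\wedge x$. Let $t^{-a}\Theta^0$, with $a\ge1$, be the leading term of a component of $\Theta(\lambda_t)$. For $s\ne0$, $\theta$ is bounded near $z+sx$. So $\Theta^0x=w(s)(z+sx)$, where $w(s)$ is rational, vanishes at infinity and has a pole only at $0$. This pole is simple because $K_ix\perp Wz$. Hence $\Theta^0\in K_i$.

As $t\to0$, $W(z+ty)$ tends to $Wz\oplus K_iy$. If $a\ge2$, the estimate gives $\Theta^0x\in K_iy$. The same holds with $y+sx$ in place of $y$, so $\Theta^0=0$ by Lemma \ref{clean}(a). Thus the pole is simple. Its residue $\Theta_i$ satisfies
\[\lim_{t\to0} t\theta_{z+ty}\equiv\Theta_ix/\det(y,x,z)\pmod{Wz\oplus K_iy}.\]
The left side does not involve $x$, so $\Theta_i$ does not depend on $x$, again by Lemma \ref{clean}(a). Therefore $\Theta(\lambda)=\sum\Theta_i/\lambda(z_i)$, the difference being regular of degree $-1$.

Letting $x\to z_i$ in \eqref{Phi} gives $\Theta_i(\delta z_i,\cdot)=0$, that is, $\Theta_i\in S^2N_i\otimes K_i$. The formula for $\Phi$ follows. Each $\Phi_i^w(\delta)$ is skew because the $N_i$ are independent. Finally, commuting two derivatives of $w$ gives
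\begin{equation}\label{str}
R(\delta,\delta')w=-(d^\nabla\Phi)^w(\delta,\delta').
\end{equation}
Evaluated at $x\in\Pi$, the right side is $\Phi^w(\delta')\delta x-\Phi^w(\delta)\delta'x$. This yields the formula for $R$.
\end{proof}

Let $Y_i\subset K_i$ be the span of the values of $R_i$, and $Y=\bigoplus Y_i$. Given $\xi\in N_i$ with $\xi\perp K_ix$, Lemma \ref{res} provides $\delta$ with $P_i\delta x=0$ and $P_i\delta x'=\xi$. Then $\Phi^w_i(\delta)$ is skew with image in $K_ix$, so it kills $\xi$. Hence
\begin{equation}\label{null}
\Theta_i(\xi,\xi)=0\qquad\text{if }\xi\perp K_ix .
\end{equation}
The same $\delta$ shows that $\Theta_i(\xi,\cdot)$ has values in $Y_i$. Such vectors $\xi$ span $N_i$ as $x$ varies, so $\Theta_i$ has values in $Y_i$. In particular $Y\ne0$.

\subsection{The action of $Y_i$ on $Z_i$}

\begin{lemma}\label{block}
For $w\in Y_i$ there are $\rho_j\in\Lambda^2(Y_jz_i)$, $j\ne i$, such that $w$ agrees on $Z_i$ with $s_w=\sum\rho_j$. Moreover, $\nabla_\epsilon Y_i\subset Y_i\oplus Y_j$ for $\epsilon\in D_j$, $j\ne i$, and
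\begin{equation}\label{image}
wv\perp\Pi\ \Rightarrow\ wv-s_wv\in N_i .
\end{equation}
\end{lemma}
\begin{proof}
We may take $w=R(\delta,\delta')w_0$ with vector fields $\delta,\delta'$ in $D_i$. By \eqref{str}, $w=\beta+\sum_{j\ne i}\rho_j$, where $\beta N_i^\perp\subset N_i$ and $\rho_j=\Phi_j^{w_0}([\delta,\delta'])\in\Lambda^2N_j$.

Along $D_i$, the vector $\dot z_i$ is orthogonal to all $N_j$. By \eqref{zdot}, $w\dot z_i\in N_i\cap Wz_i=0$.

Let $\epsilon\in D_j$ with $j\ne i$. Since $R(\epsilon,D_i)=0$, the Bianchi identity gives $\nabla_\epsilon w\in Y$. So $w\dot z_i$ lies in $\bigoplus_{l\ne i}Y_lz_i$, and it equals $\beta\dot z_i+\rho_j\dot z_i\in N_i\oplus N_j$. By independence, $\beta\dot z_i=0$, $\rho_j\dot z_i\in Y_jz_i$ and $\nabla_\epsilon w\in Y_i\oplus Y_j$. As $P_j\dot z_i$ ranges over $N_j$, we get $\rho_j\in\Lambda^2(Y_jz_i)$.

Finally, the skew map $w-s_w$ kills $Z_i$, and $s_wV\perp\Pi$. This gives \eqref{image}.
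\end{proof}

\begin{prop}\label{kill}
Every $w\in Y_i$ vanishes on $Z_i$.
\end{prop}
\begin{proof}
Fix $j\ne i$, and take $x\in\Pi$ close to $z_i$ but not on the line $z_iz_j$. Choose $\epsilon\in D_j$ such that $\xi=\dot z_i$ is orthogonal to $K_jx$. Then $\xi\perp K_lx$ for all $l$, and $w\xi=\rho_j\xi=w'z_i$ with $w'\in Y_j$. Put $\zeta=w'\xi$.

The vector $\xi$ is orthogonal to $w'z_j$, $w'x$ and $w'z_i$, so $\zeta\perp\Pi$. Also $s_{w'}\xi=0$. Thus $\zeta\in N_j$ by \eqref{image}.

Follow a curve tangent to $D_j$ with initial velocity $\epsilon$. Extend $w$ along it as a section of $Y_i$ whose covariant derivative lies in $Y_j$. By \eqref{zdot} this derivative is $-w'$, where $w\dot z_i=w'z_i$ along the curve. Differentiating once more,
\[2\zeta=w\ddot z_i+\Phi^w_j(\epsilon)\xi-(\nabla_\epsilon w')z_i .\]
The second term lies in $K_jz_i$ by \eqref{null}. So does the third, by \eqref{zdot} and because $w'\dot z_j=0$ along $D_j$. Hence $w\ddot z_i\perp\Pi$, and \eqref{image} gives $\zeta\in N_i+\sum_lK_lz_i$. Since $\zeta\in N_j$, we obtain $\zeta\in K_jz_i$. In particular $\zeta\perp wx$.

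By \eqref{osc}, $[w,w']f$ vanishes on $\Pi$, so $[w,w']$ agrees on $\Pi$ with some $w''\in W$. We have $w''z_i=s_w(w'z_i)\in Yz_i$, so $w''\in\bigoplus K_l$. Therefore
\[0=\ip{w''x,\xi}=-\ip{w'x,w\xi}+\ip{wx,\zeta}=-\ip{w'x,w'z_i}.\]
For $x$ close to $z_i$, the form $\ip{w'x,w'z_i}$ is positive definite on $K_j$. Hence $w'=0$. So $\rho_j$ kills the orthogonal complement of $K_jx$ in $N_j$ for all these $x$, and $\rho_j=0$ by Lemma \ref{clean}(a).
\end{proof}

\subsection{An invariant subspace}
Fix $i$ with $Y_i\ne0$, and let $D'=\sum_{j\ne i}D_j$. By Lemma \ref{block}, Proposition \ref{kill} and \eqref{zdot}, the bundle $Y_i$ has the following property:
\begin{center}
$(*)$\quad it lies in $K_i$, it kills $Z_i$, and it is parallel along $D'$.
\end{center}
If $w$ is a section of a bundle $X$ with this property, then differentiating $wZ_i=0$ gives
\begin{equation}\label{diff}
\ip{(\nabla_\delta w+\Phi^w(\delta))Z_i,Z_i}=0 .
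\end{equation}
Let $\delta\in D_i$. Then $\Phi^w(\delta)Z_i=0$. By \eqref{zdot}, $\nabla_\delta w$ lies in $K_i$ and maps $Z_i$ into $Wz_i\subset Z_i$. So it kills $Z_i$ by \eqref{diff}. Since $R(D',D_i)=0$, the bundle $X+\nabla_{D_i}X$ is again parallel along $D'$. Thus it also satisfies $(*)$.

Iterating, we reach a parallel bundle $X\supset Y_i$ with $(*)$. The projection $Z_i\to\bigoplus_{j\ne i}N_j$ is onto, so \eqref{diff} gives $\Phi^w_j=0$ for $w\in X$ and $j\ne i$.

Let $U=\sum_{w\in X}wV\neq0$. The image of $\delta w=\nabla_\delta w+\Phi_i^w(\delta)$ lies in $U+Y_i\Pi=U$. So $U$ is constant on $\PP$. It is orthogonal to $z_i$, and $z_i$ sweeps out a set that contains an open subset of its leaf. This contradicts Lemma \ref{span}, and Theorem \ref{main} is proved in this case.

\section{The boundary of the leaf space}\label{walls}

Now assume that a generic line has a singular point. For a stratum $\Sigma$, the pairs $(x,y)$ with $x\in\Sigma$ and $y\in\nu_x$ form a set of dimension $\dim V+\dim(\Sigma/\F)$. So a generic line meets only those singular strata for which $\dim(\Sigma/\F)=c-1$. We call them \emph{walls}.

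At a point $x$ of a wall $\Sigma$ we have $\nu_x=H_x\oplus M_x$, where $M_x$ is the normal space of $\Sigma$. The leaves of $\F_x$ are the products of a point of $H_x$ with a sphere centered at the origin of $M_x$. Let $\phi$ be the squared distance to $\Sigma$ and $\pi$ the foot point projection. A basic analytic function near $x$ is a function of $\phi$ and $\pi$. If it vanishes on $\Sigma$, it is divisible by $\phi$.

\subsection{The wall polynomial}

\begin{lemma}\label{wallpol}
Each wall $\Sigma$ has an irreducible homogeneous basic polynomial $F_\Sigma\ge0$ that vanishes on $\Sigma$ and divides every basic polynomial vanishing on $\Sigma$. Let $F$ be a product of distinct polynomials $F_\Sigma$, of degree $2g$.
\begin{enumerate}
\item[(a)] On any line on which $F\not\equiv0$, all complex zeros of $F$ are real singular points. On a generic line $\ell$ they are wall points $x_1,\dots,x_g$, and
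\begin{equation}\label{gradF}
F=\mathrm{const}\cdot\prod\lambda_a^2,\qquad \tfrac12\grad\log F=\sum\eta_a/\lambda_a .
\end{equation}
Here $\eta_a$ is a unit vector spanning the projection of $\ell$ to $M_a=M_{x_a}$, and $\lambda_a=\ip{\eta_a,\cdot}$.
\item[(b)] If a line through $z$ contains a regular point, then the order of $F$ at $z$ equals its order along that line.
\item[(c)] If $p$ is regular and $0\ne u\in\nu_p$, then $F(p+tu)$ is not constant.
\end{enumerate}
\end{lemma}
\begin{proof}
The Gram determinant of the gradients of $c$ independent basic polynomials vanishes on $\Sigma$, so it is divisible by $\phi$. Let $F_\Sigma$ be its real irreducible factor that is divisible by $\phi$. Then $F_\Sigma$ divides every polynomial that is divisible by $\phi$.

Since $|\grad\phi|^2=4\phi$, the polynomial $F_\Sigma$ divides $|\grad F_\Sigma|^2$. So it has no smooth real zeros, and we may take $F_\Sigma\ge0$. Its average over the leaves is a nonzero multiple of $F_\Sigma$ of the same degree. Hence $F_\Sigma$ is basic.

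(a) Near $\Sigma$, the space $\nu_y$ is spanned by $\grad\phi$ and by gradients of functions of $\pi$. So at generic complex points of $\{\phi=0\}$, and therefore of $\{F=0\}$, the continuation of $\nu_y$ is tangent to $\{F=0\}$.

Suppose the generic line had a zero of $F$ at a point where $W$ is injective. Evaluation at that point is a submersion on $\mathcal N_\C$. So the generic line would cross $\{F=0\}$ transversally at a generic point, which we have just excluded. By \eqref{real}, all zeros are therefore real singular points. This passes to limits of generic lines. It also shows that $F>0$ at regular points.

At a generic wall point where $F$ vanishes, $F/\phi$ is a unit because $F$ is reduced. This gives the first formula in \eqref{gradF}. The difference of the two sides of the second formula has no poles and has degree $-1$.

(b) Let $y\in\nu_z$ be the direction of the line. By (a) and (F1), $F(z+ty')$ has no complex zeros in a fixed punctured disc, for all $y'\in\nu_z$ near $y$. By Hurwitz's theorem its order at $t=0$ does not depend on $y'$. By (F1) this is the order of $F$ at $z$.

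(c) Otherwise $F$ has order $2g$ at $u$, by (b), and hence along $L_u$. Then $L_u$ lies in the proper subspace $\{v:\partial_vF=0\}$, contrary to Lemma \ref{span}.
\end{proof}

Let $\Pi=\ell+\R u$ be a plane of $\PP$. The zero set of $F|_\Pi$ near $x_a$ is a curve in a wall, and it contains its tangent lines by (F2). So $F|_\Pi$ is a multiple of $\prod\lambda_a^2$. Write $\ell_a=\Pi\cap\ker\lambda_a$. By (c), the lines $\ell_a$ have no common point; in particular $g\ge3$. A \emph{crossing} is a point $z$ lying on $g_z\ge2$ of these lines. By (b), $F$ has order $2g_z$ at $z$.

Let $S_x^\eta$ be the shape operator of the wall at $x$. The common kernel of these operators is the \emph{nullity}. Where it has minimal dimension, it integrates to open parts of linear subspaces along which $M_x$ is constant.

\begin{lemma}\label{shape}
The normal space of the wall along $\ell_a$ is constantly $M_a$, and
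\[S^\eta_x=\sum_z S^\eta_z/(x\wedge z),\qquad x\in\ell_a,\]
where $z$ runs over the crossings on $\ell_a$. Each $S_z^\eta$ vanishes on $M_a^\perp\cap N_z^\perp$. The operator $S_{z'}^\eta$ vanishes on $K_zx$ for $z'\ne z$.
\end{lemma}
\begin{proof}
At a wall point, $\Hess F$ is $2F_1$ times the projection onto $M_x$, where $F_1=F/\phi$. On $\ell_a$, the quotient $\Hess F/\prod_{b\ne a}\lambda_b^2$ has degree $0$ and no poles. So it is constant.

Next, $D^3F(v,v',\eta)=-2F_1\ip{S^\eta_xv,v'}$ for tangent vectors $v,v'$. Hence $S_x^\eta$ has degree $-1$ and only simple poles, at the crossings. The residue at $z$ comes from the leading Taylor term $F_z$ of $F$ at $z$. The order of $F$ at $z$ is constant on $\PP$, so $F_z$ is invariant under translations by $Z_z$. Thus $Z_z\perp M_a$, and $S^\eta_z$ vanishes on $Z_z+\ell_a=M_a^\perp\cap N_z^\perp$.

For $w\in K_z$, the map $S_x^\eta(wx)$ describes the derivative of $M_a$ along $w$, so it does not depend on $x\in\ell_a$. Since $wx$ is $x\wedge z$ times a fixed vector, the last assertion follows.
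\end{proof}

Put $E_a=M_a\cap\eta_a^\perp$. Rotating the $M_a$-component of $u$ gives lifts of $\Pi$, so $E_a\otimes\lambda_a\subset W$. By symmetry,
\begin{equation}\label{orth}
E_a\perp M_b\qquad(a\ne b).
\end{equation}

\subsection{A dichotomy}

\begin{prop}\label{dich}
Either $\F$ is polar, or there is a wall $\Sigma$ such that $F_\Sigma(x+\eta)=F_1(x)|\eta|^2$ for all $x\in\Sigma$ and $\eta\in M_x$, with a function $F_1$ on $\Sigma$.
\end{prop}
\begin{proof}
Let $F$ be the product of all the distinct $F_\Sigma$, and let $E=\bigoplus E_a$. By symmetry, $W=W'\oplus\bigoplus E_a\otimes\lambda_a$ with $W'\subset\Hom(\Pi,E^\perp)$. Lemma \ref{res} applies to $W'$. So the spaces $N_z\cap E^\perp$ of the crossings are independent, and $N_z$ is the sum of $N_z\cap E^\perp$ and the $E_a$ with $z\in\ell_a$.

At a wall point $x$ with unit normal $\eta$, write
\[F(x+s\eta)=F_1s^2+F_2s^4+\cdots=F_1s^2\prod(1-\mu_js).\]
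The $\mu_j$ are real by Lemma \ref{wallpol}(a). So $\tau=F_2/F_1=-\frac12\sum\mu_j^2\le0$. On $\ell_a$, the function $\tau$ is rational of degree $-2$, with poles only at crossings. If $\tau=0$ on some $\ell_a$ throughout $\PP$, then the second alternative holds.

Call a crossing $z\in\ell_a$ \emph{flat} for $a$ if all $S^\eta_z$ have image in $K_zx$, where $x$ is a generic point of $\ell_a$.

\step1 \emph{At least two crossings on $\ell_a$ have $S_z\ne0$.}

If none does, the wall is linear, contrary to Lemma \ref{span}. Suppose that only $z$ does, and let $\Sigma$ be the wall through the points $x\in\ell_a$ near $z$. By (F1), $(\Sigma-z)/t$ converges smoothly near $x$, as $t\to0$, to a cone $\Sigma_0$. This cone is invariant under translation by $z$, and its shape operators at $x$ are those of $\Sigma$.

The Gauss image of $\Sigma_0$ lies in the Zariski closure of the Gauss image of $\Sigma$. That closure is irreducible and has no larger dimension. So the two closures agree, and $z$ is tangent to $\Sigma$ everywhere. The same holds for the nearby points of $L_z$, contrary to Lemma \ref{span}.

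\step2 \emph{If $z$ is flat and $S_z\ne0$, then $\tau$ has a pole at $z$.}

For $x\in\ell_a$ near $z$, Lemma \ref{shape} shows that $S_x^\eta$ has an eigenvalue $\mu$ of order $1/(x\wedge z)$ whose eigenspace lies in $T_x$. Let $e$ be its multiplicity. The leaf through $x+\eta/\mu$ then has dimension at most $k-e$.

As $\Pi$ varies, $(x,\eta)$ covers an open subset of the unit normal bundle. On it the map $x+\eta/\mu$ has rank at least $\dim V-1-e$. So its generic values lie in a wall. Hence $F(x+\eta/\mu)=0$ and $|\tau|\ge\mu^2/2$.

\step3 \emph{If $z$ is not flat, then after moving $\Pi$ slightly about $\ell_a$ there are a regular $y\in\Pi$ and $\xi\in M_a^\perp$ with $\xi\perp K_zy$ and $\ip{S_z^{\eta_a}\xi,\xi}\ne0$.}

Suppose not. The nearby planes through $\ell_a$ include $\ell_a+\R(h+\eta)$, with fixed $h\in H_x$ and with $\eta$ in an open subset of $M_a$. Take $y=x+s(h+\eta)$. Given $v\in M_a^\perp$ with $v\perp K_zx$, there are admissible vectors $\xi=v+sv_1+O(s^2)$, where $\ip{v_1,wx}=-\ip{v,w(h+\eta)}$ for $w\in K_z$.

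At order $0$ we get $S_z^\eta v=wx$ for some $w\in K_z$. At order $1$ we get $\ip{v,w(h+\eta)}=0$. By Lemma \ref{shape} this reads
\[\ip{v,wh}=|wx|^2/(x\wedge z),\]
where $wh$ is the derivative along $wx$ of the foliated field $h$ of the wall. Under scaling of $\eta$ the left side is linear and the right side is quadratic. So $S_z^\eta v=0$, and $z$ is flat.

\step4 \emph{If $z$ is not flat, then $\tau$ has no pole on $\ell_a$ other than $z$.}

Take $\xi$ as in Step 3. By the independence above, we may change $\xi$, keeping $P_z\xi$ and $\lambda_a(\xi)=0$, so that $\xi\perp E$ and $\xi\perp N_{z'}$ for all crossings $z'\ne z$. Put $V'=\Pi+\R\xi$.

Let $b$ run over the indices with $z\notin\ell_b$. By Lemma \ref{shape}, $V'\cap\ker\lambda_b$ lies in the nullity along $\ell_b$. So an open part of it lies in the wall, with normal space $M_b$. Thus on $V'$
\[F=F'\prod_b\lambda_b^2,\qquad \tfrac12\grad\log F=\sum_b\eta_b/\lambda_b+G/F',\]
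with polynomials $F'$ and $G$ of degrees $2g_z$ and $2g_z-1$. They vanish at $z$ to the order of their degrees, so they are invariant under translation by $z$. Moreover, $F'$ is a multiple of $F_z|_{V'}$.

We have $V'\subset T_z+\lim_{t\to0}\nu_{z+ty}$. Hence $F'$ has only real zeros on affine lines parallel to $y$, by Lemma \ref{wallpol}(a). Since $F'\ge0$, its double zero at a generic $x\in\ell_a$ continues to a real curve $x_t=x+t\xi+\psi(t)y$ in the wall. Here $\psi(0)=\psi'(0)=0$, and $\psi''(0)\ne0$ by the choice of $\xi$.

Let $\ell^t$ be the span of $z$ and $x_t$, for small $t\ne0$. On $\ell^t$ we have $\Hess F(y)=2\,\partial_yG\prod_b\lambda_b^2$. So $\ell^t$ has a constant unit normal $\eta^t$, and $F_1|_{\ell^t}$ is a multiple of $\prod_b\lambda_b^2$ times a power of a linear form vanishing at $z$.

The zeros of the $\lambda_b$ on $\ell^t$ are distinct. To see this, suppose $\ell_b$ and $\ell_{b'}$ cross $\ell_a$ at the same point $z'$. Since $V'\subset Z_{z'}+\Pi$, the form $\lambda_a$ is a combination of $\lambda_b$ and $\lambda_{b'}$ on $V'$. But $\lambda_a$ vanishes on $\ell^t$ only at $z$.

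Compute $F_2$ on $\ell^t$ using $\eta^t$. Where $F_1>0$ we have $F_2\le0$: the line in direction $\eta^t$ is horizontal, and the coefficient of $s^3$ vanishes identically on $\ell^t$. Where $F_1=0$ we have $F_2\ge0$, because $F\ge0$. So $F_2$ vanishes to order at least two at each zero of a $\lambda_b$. Thus $\tau|_{\ell^t}$ has no pole other than $z$. Now let $t\to0$.

\step5 \emph{Conclusion.}

Suppose some crossing on some $\ell_a$ is not flat. By Steps 1, 2 and 4 there is a second one that is not flat. By Step 4, $\tau$ has no poles on $\ell_a$, so $\tau=0$.

Otherwise all crossings are flat, so $H_x$ lies in the nullity at the wall points. Then $\eta_a\in\nu(\ell)$. For $p\in\ell$ close to $x_a$, the vector $\pm\eta_a$ is the gradient at $p$ of the distance to the wall. So $\eta_a$ is stationary when $\ell$ turns about $p$. This condition is algebraic in $p$, so it holds for every generic $p\in\ell$.

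Hence $F|_{\nu_p}$ is a multiple of $\prod\lambda_a^2$. By Lemma \ref{wallpol}(c), the $\eta_a$ span $\nu_p$. Thus $\nu(\ell)=\nu_p$ for generic $\ell\ni p$. The O'Neill tensor vanishes, and $\F$ is polar.
\end{proof}

\section{End of the proof of Theorem \ref{main}}\label{end}

Thorbergsson's theorem \cite{Th} says that a compact, full, irreducible isoparametric submanifold of codimension at least three in Euclidean space is a principal orbit of an \emph{$s$-representation}, the isotropy representation of a symmetric space. This settles the polar case. So we assume the second alternative of Proposition \ref{dich}, and from now on $F=F_\Sigma$, of degree $2g\ge6$.

\begin{prop}\label{srep}
The leaves of $\F$ are contained in the orbits of an irreducible $s$-representation of rank $g$ with Weyl group $B_g$. On a section, $F$ is a multiple of $s_1^2\cdots s_g^2$.
\end{prop}
\begin{proof}
Put $Df=\frac14\ip{\grad\log F,\grad f}$. For $f\in\A$, the polynomial $\ip{\grad F,\grad f}$ is basic and vanishes on $\Sigma$. So $D$ is a derivation of $\A$ of degree $-2$, and $P(t)=e^{tD}F$ lies in $\A[t]$.

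Along the flow of $\frac14\grad\log F$, the function $|x|^2$ grows at rate $g$, and $\log F$ grows at rate at least $g^2/|x|^2$. So $P$ has degree $g$ in $t$, with constant leading coefficient. Normalize $P=\prod(t+\phi_a)$. It is irreducible over $\R$ because $P(0)=F$ is.

Near $\Sigma$ we have
\[\grad\log F(x+\eta)=2\eta/|\eta|^2+(1-S^\eta_x)^{-1}\grad\log F_1(x).\]
The left side has no pole for real $\eta\ne0$, so $S^\eta_x\grad\log F_1=0$. Therefore $D\phi=1$, and $D$ preserves the functions of $\pi$. Hence $P=(t+\phi)P_1$, where the coefficients of $P_1$ are functions of $\pi$. By irreducibility, the identities that this gives for the root $\phi$ hold for all the $\phi_a$:
\[\ip{\grad\phi_a,\grad\phi_b}=4\delta_{ab}\phi_a .\]
Applied to conjugate roots, this shows that the $\phi_a$ are real. They are then nonnegative. The basic quadratic form $\sum\phi_a$ has a saturated kernel, so it equals $|x|^2$.

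Where the $\sigma_a=\sqrt{\phi_a}$ are distinct and positive, $\sigma$ is a Riemannian submersion between open subsets of flat spaces. Its O'Neill tensor vanishes. So the $\grad\sigma_a$ are parallel normal fields of a compact connected fiber component $Q$, and they are constant along its normal spaces.

The map $x\mapsto\sum s_a\grad\sigma_a(x)$ sends $Q$ into the set where $P=\prod(t+s_a^2)$. If the $s_a^2$ are distinct and positive, it has a local inverse of the same kind. So the focal points of $Q$ lie on the mirrors of $B_g$. Hence the principal curvatures of $Q$ along parallel normal fields are constant, and $Q$ is isoparametric.

The parallel foliation of $Q$ is coarser than $\F$, so it is irreducible, and Thorbergsson's theorem applies. Its Weyl group is an irreducible reflection subgroup of $B_g$. It contains a sign change, because $\{F=0\}$ consists of singular orbits. So it is $B_g$.
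\end{proof}

\begin{prop}\label{matrix}
Either $\F$ is the orbit foliation of this $s$-representation, or $V=\K^{s\times g}$ with $\K=\R,\C$ or $\mathbb H$, and the group $G_s=SO(s)$, $U(s)$ or $Sp(s)$ of left multiplications preserves every leaf.
\end{prop}
\begin{proof}
If generic lines lie in sections, then the first alternative holds. We use two general observations.

\emph{The spaces $M_a$ of a generic line are mutually orthogonal.} On $H_{x_a}\oplus\R\eta_a$, the polynomial $F/\lambda_a^2$ is hyperbolic with respect to $x_a$, and it is constant on $x_a+\R\eta_a$. By G\aa rding's theorem on lineality spaces \cite{Ga}, it is invariant under translation by $\eta_a$. Now \eqref{gradF} gives $\eta_a\perp\eta_b$, and \eqref{orth} gives the rest.

\emph{The variety of complex lines with labeled points $x_1,\dots,x_g$ is irreducible.} Indeed, it is \'etale over an open subset of $\mathcal N_\C$. The labeled lines contained in sections form a connected subset, and it contains whole fibers because the Weyl group permutes the labels arbitrarily. So an algebraic relation among some of the labeled points of a generic line persists under all permutations.

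The irreducible $s$-representations with Weyl group $B_g$, $g\ge3$, fall into four families \cite{He}. In each, the wall consists of the elements of rank $g-1$.

(i) \emph{$V=\K^{s\times g}$, where $s\ge g$, and $s>g$ if $\K=\R$.} Let $p,q$ span a generic line, and let $e_a$ be a unit vector in $\ker x_a$. Then $qe_a=\mu_ape_a$ with distinct real $\mu_a$, so the $e_a$ form a basis. The space $M_a$ consists of the matrices $fe_a^*$ with $f\perp\operatorname{im}x_a$.

If $s>g$, then $M_a\perp M_b$ forces $e_a\perp e_b$. If $s=g$, it forces the kernels or the cokernels to be orthogonal. By the second observation the same alternative holds for all pairs, and after taking adjoints we may assume it is the first. Then $q=pY$ with $Y$ Hermitian. So $\nu_p$ is orthogonal to $G_sp$, and $G_s$ fixes $\A$.

(ii) \emph{$V=S^2\C^g$ or $\mathfrak{sp}(g)$.} Here $M_a$ consists of the forms supported on $\ker x_a$. So these kernels are mutually orthogonal. They diagonalize $p$ and $q$, with real ratios on the diagonal. Hence $\ell$ lies in a section.

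(iii) \emph{$V=\Lambda^2\R^{2g+1}$ or $\Lambda^2\C^{2g+1}$.} The vector of principal Pfaffians has degree $g$ and vanishes at the $g$ points $x_a$. So the elements of $\ell$ have a common kernel vector. On its orthogonal complement we argue as in (ii).

(iv) \emph{$V=\Lambda^2\C^{2g}$ or $\C^{27}$.} Then $V$ is a complex Jordan algebra and $F=|\Delta|^2$, where $\Delta$ is its norm. If three of the $\lambda_a$ were dependent on $\nu(\ell)$, all triples would be, and they would have a common zero. So we may assume that each crossing $z$ lies on exactly two lines $\ell_a,\ell_b$. It then has rank $g-2$.

We use the orthogonal Peirce decomposition $V=J_2\oplus J_1\oplus J_0$ at $z$, see \cite{Lo}. The space $J_0=\C^{d+2}$, with $d=4$ or $8$, is the normal space to the locus of rank $g-2$. The space $J_1$ is a sum of half-spin modules. The leading term of $\Delta(z+y)$ is a nondegenerate quadratic form $\mathsf q(y_0)$. The derivative of the cubic term in the $J_1$ directions is a nonzero multiple of the Clifford product $y_0\cdot y_1$.

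Let $y\in\ell_a$ be generic. Then $y_0$ is a nonzero point of the cone $C=\{\mathsf q=0\}$. Since $M_a$ is constant along $\ell_a$, we have $y_0\cdot y_1=0$. We claim that $y_1=0$.

Otherwise $I=\{v\in J_0:v\cdot y_1=0\}$ is a complex isotropic subspace. Let $\F'$ be the restriction to $J_0$ of the infinitesimal foliation of $\F_z$ at $y_1+y_2$. Near $y_0$, the cone $C$ is a stratum of $\F'$, because the wall of $\F_z$ is $C\times(\nu_z\cap J_0^\perp)$. Applying $y_0\cdot y_1=0$ to the lifts of $\Pi$ that fix $z$ shows that the leaf $L'$ of $\F'$ through $y_0$ lies in $I$.

For $v\in L'$, the normal space of $L'$ in $C$ is contained in $C$, by (F2). So its complex span is isotropic and has dimension at most $d/2+1$. It contains $v$ and $T_vC\cap I^\perp$, where $\perp$ refers to the Euclidean metric. Counting dimensions, $\dim_\C I=d/2+1$, and $T_vL'$ contains the complex hyperplane of $I$ orthogonal to $v$.

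These hyperplanes form a contact distribution, so $L'$ is a whole sphere $S^{d+1}\subset I$. Its normal bundle in $C$ is the sum of the radial line and the conjugate of the contact distribution. So it is isomorphic to $TS^{d+1}$. It is also flat, by the Bott connection. But $S^5$ and $S^9$ are not parallelizable \cite{BM}. This proves the claim.

The same holds on $\ell_b$, so $\Pi\subset J_2\oplus J_0$. By \eqref{gradF}, $\eta_a,\eta_b\in J_0$, and the other $\eta_{a'}$ lie in $J_2$. As this holds at every crossing and $g\ge3$, the rank one elements $\eta_a$ are orthogonal in the Jordan sense. So they span a section. The map $\frac12\grad\log F$ acts on sections by $s_a\mapsto1/s_a$. By \eqref{gradF}, $\ell$ lies in that section.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We argue by induction on $\dim V$. It remains to treat $V=\K^{s\times g}$, when $G_s$ preserves the leaves and generic lines do not lie in sections.

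Put $s'=g$ if $\K=\R$, and $s'=g-1$ otherwise. The proper subspace $V'=\K^{s'\times g}$ is the fixed set of the group $\Gamma=O(s-s')$, $U(s-s')$ or $Sp(s-s')$, which preserves every leaf. By averaging vector fields over $\Gamma$, the components of the sets $L\cap V'$ form an s.r.f.\ $\F'$ with closed leaves and normal spaces $\nu_x\cap V'$. Singular values are constant on the leaves of $\F$. So a leaf that meets $V'$ satisfies $L=G_s(L\cap V')$.

\emph{The foliation $\F'$ is irreducible.} The squared distance to a proper saturated subspace of $V'$ is $G_{s'}$-invariant, so it has the form $\operatorname{Re}\operatorname{tr}(x^*xB)$. On a leaf $L$ that meets $V'$, this function takes finitely many values, so it is constant. Some nonzero leaf of $\F$ then lies in its kernel, contrary to Lemma \ref{span}.

\emph{The foliation $\F'$ has higher rank.} Let $x,y$ span a generic line $\ell$ of $\F'$. The space $\nu(\ell)$ is $\Gamma$-invariant. Its vectors $u\perp V'$ satisfy $ux^*=uy^*=0$. So $\nu(\ell)\subset V'$, unless $s'=g-1$ and $\ker x\subset\ker y$. If this exception were generic, we would have $pe_a\perp pe_b$ in part (i) above. Then generic lines of $\F$ would lie in sections, which we have excluded.

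By induction, $\F'$ is the orbit foliation of a compact connected group $G'\supset G_{s'}$. It preserves singular values. An irreducible $s$-representation of rank at least two is the largest connected group with its orbits \cite{Da}. So $G'=G_{s'}\cdot H$, with $H$ a connected group of right multiplications. Hence the leaves of $\F$ that meet $V'$ are orbits of $G_s\times H$.

For $\K=\R$ these are all the leaves. Otherwise, basic polynomials are functions of $x^*x$, and the automorphism $e^{tD}$ of $\A$ is induced by $x^*x\mapsto x^*x+t\,\mathrm{Id}$. Subtracting the least eigenvalue reduces every leaf to one that meets $V'$, and this commutes with $H$. So all leaves are orbits of $G_s\times H$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{curv} and \ref{dim}]
If $\F$ is irreducible and inhomogeneous, then Theorem \ref{main} gives $\nu(\ell)=\ell$ for generic $\ell$. For orthonormal $p,q$ spanning $\ell$, the space $\nu(\ell)\cap p^\perp$ is the kernel of $A_q$. So Corollary \ref{curv} follows from O'Neill's formula. Also $2=\dim(W\ell)^\perp\ge n+1-2k$, which gives Corollary \ref{dim}.
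\end{proof}

\end{document}
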